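\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Fractional parts of quadratic polynomials]{Fractional parts of quadratic polynomials below the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real quadratic polynomial $f$ with irrational leading coefficient satisfies
\[
\|f(n)\|<n^{-1/2}(\log n)^{-3/4+\e}
\]
for infinitely many integers $n$, where $\|\cdot\|$ is the distance to the nearest integer. If the leading coefficient is algebraic, then $f(1),\dots,f(N)$ are equidistributed modulo one in all intervals of length $N^{-1/2}(\log N)^{-3/4+\e}$. These results pass the limit $N^{-1/2}$ set by square root cancellation in Weyl sums.
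\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $f(x)=\alpha x^2+\beta x+\gamma$, where $\alpha$ is irrational. One expects that $\|f(n)\|<n^{-1+\e}$ infinitely often, even if $n$ is required to be prime. For primes, Baker \cite{bak} obtained the exponent $37/210$. Results over the primes are built on estimates for the same problem over the integers, where Weyl's method \cite{weyl} gives infinitely many solutions of
\begin{equation}\label{eq1.1}
\|f(n)\|<n^{-1/2+\e}.
\end{equation}
The exponent $1/2$ was obtained uniformly in the coefficients by Heilbronn \cite{heil} for $\beta=\gamma=0$, and by Schmidt \cite{sch} for $\gamma=0$. When $\beta=\gamma=0$, Zaharescu \cite{zah} replaced $1/2$ by $2/3$ in \eqref{eq1.1}, using the homogeneity of the problem. For general $f$, I know of no earlier proof that $\liminf n^{1/2}\|f(n)\|=0$, even for $f(x)=\sqrt2\,x^2+\gamma$ with $\gamma$ arbitrary.

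\begin{thm}\label{thm1}
Let $\alpha$ be irrational, let $\beta$, $\gamma$ be real, and let $\e>0$. There are infinitely many positive integers $n$ with
\[
\|\alpha n^2+\beta n+\gamma\|<n^{-1/2}(\log n)^{-3/4+\e}.
\]
\end{thm}

We can in fact count the solutions. Let $a$, $q$ be integers with
\begin{equation}\label{eq1.2}
q\ge 1,\qquad (a,q)=1,\qquad |\alpha-a/q|\le q^{-2}.
\end{equation}

\begin{thm}\label{thm2}
Suppose that \eqref{eq1.2} holds with $N^{1+\e}\le q\le N^{3/2-\e}$, and that
\[
N^{-1/2}(\log N)^{-3/4+\e}\le\delta\le 1/2.
\]
Then
\[
|\{1\le n\le N:\|f(n)\|<\delta\}|=(2+o(1))\,\delta N
\]
as $N\to\infty$, uniformly in $\alpha$, $\beta$, $\gamma$ and $\delta$.
\end{thm}

If $\|j\alpha\|\gg j^{-\theta}$ for all $j\ge1$, where $\theta<3/2$, then consecutive convergents to $\alpha$ have denominators $q_{i+1}\ll q_i^\theta$. For small $\e$, Theorem~\ref{thm2} then applies to every large $N$. By Roth's theorem this covers all real algebraic irrationals. For such $\alpha$, the largest gap between the points $f(1),\dots,f(N)$ modulo one is therefore $O(N^{-1/2}(\log N)^{-3/4+\e})$.

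To see the obstacle, fix a smooth real function $w$ supported in $[-2,2]$, and let
\[
S(h)=\sum_{n\in\mb Z}w(n/N)\,e(hf(n)).
\]
The error term in Theorem~\ref{thm2} is essentially the average of $S(h)$ over $1\le h\le 1/\delta$. The typical size of $S(h)$ is $N^{1/2}$, and this exceeds the main term once $\delta$ is much smaller than $N^{-1/2}$. Better bounds for the individual sums cannot help. We need cancellation between them.

\begin{thm}\label{thm3}
Suppose that \eqref{eq1.2} holds, and that
\begin{equation}\label{eq1.3}
H\le N,\qquad N^{1+\e}\le q\le HN^{1-\e}.
\end{equation}
Then, uniformly in $\alpha$, $\beta$ and $\gamma$,
\[
\sum_{1\le h\le H}S(h)\ll HN^{1/2}(\log N)^{-3/4+\e}.
\]
\end{thm}

For $\beta=\gamma=0$ this is an average of a theta function over the points $h\alpha+iN^{-2}$ of a closed horocycle. Marklof and Str\"ombergsson \cite{ms} studied the distribution of such points by spectral methods. Their results for explicit $\alpha$ need $H$ larger than $N$, whereas Theorem~\ref{thm2} needs $H$ near $N^{1/2}$.

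Our argument is elementary. We write most $h$ as $dpu$, where $d$ is small, $p$ is a much larger prime, and $u$ is nearly as large as $H$. Following Hardy and Littlewood \cite{hl}, we transform $S(dpu)$ by Poisson summation, but we use a rational approximation to $u\alpha$ alone. The result depends on $u$ through six real parameters, two residues to a small modulus, and the reduction modulo $p$ of one fraction $g/r$. There are so many $u$ that we can afford to fix everything except this last residue. The fractions $g/r$ are distinct, and two distinct fractions are congruent modulo few primes. Hence the last residue is well spread for most $p$, and we may average over all its values. This gives square root cancellation in $d$, up to a power of $\log N$.

The remark about congruent fractions is the principle of Gallagher's larger sieve \cite{gal}. The grouping of transformed sums with nearly equal parameters recalls the method of Bombieri and Iwaniec \cite{bi}. The discarding of integers without convenient prime factors is familiar from the work of K\'atai \cite{kat}, and from that of Karatsuba \cite{kar} on short Kloosterman sums.

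The discarded $h$ include the primes, and for this reason our saving is only a power of $\log N$. We do not obtain an exponent larger than $1/2$ in \eqref{eq1.1}, nor do we improve the exponent over the primes.

Section~\ref{sec2} bounds the contribution of sparse sets of $h$. The main estimate is in Section~\ref{sec3}. Theorem~\ref{thm3} is proved in Section~\ref{sec4}, and Theorems~\ref{thm1} and~\ref{thm2} are deduced in Section~\ref{sec5}.

We use the following notation.
\medskip

\noindent $e(\theta)=e^{2\pi i\theta}$, and $\{\theta\}$ is the fractional part of $\theta$.\smallskip

\noindent $\e$ is a small positive number, $N$ is large in terms of $\e$, and $L=\log N$.\smallskip

\noindent $A$ is an arbitrarily large constant.\smallskip

\noindent Implied constants may depend on $\e$, $A$ and fixed smooth functions.\smallskip

\noindent $y\sim Y$ means $Y<y\le2Y$.\smallskip

\noindent $p$ and $\ell$ denote primes, and $\tau$ is the divisor function.\smallskip

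\noindent In a fraction $\bar x/y$, the integer $\bar x$ is an inverse of $x$ modulo $y$.\medskip

We assume \eqref{eq1.2} and \eqref{eq1.3} throughout Sections~\ref{sec2}--\ref{sec4}. They imply that $H\ge N^{2\e}$ and
\begin{equation}\label{eq1.4}
\|j\alpha\|\ge\frac1{2q}\qquad(1\le j\le q/2).
\end{equation}

\section{Sums over sparse sets}\label{sec2}

Let $\mc P$ be a set of primes. Call a positive integer \emph{$\mc P$-free} if it has no prime factor in $\mc P$. Write $\tau_{\mc P}(n)$ for the number of $\mc P$-free divisors of $n$, and let
\[
\Pi=\prod_{p\le N,\ p\notin\mc P}\Big(1+\frac1p\Big).
\]
Thus $1\le\Pi\ll L$. We put $J=\lceil12/\e\rceil$ and $C=2^{2J+1}$ for the rest of the paper.

\begin{lem}\label{lem1}
For $0<X\le N^3$ and $\Delta>0$, we have
\[
\sum_{\substack{1\le n\le X\\ \|n\alpha\|\le\Delta}}\tau_{\mc P}(n)\ll X\Delta\,\Pi^C+N^{\e/2}\Big(\frac Xq+q\Delta\Big).
\]
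\end{lem}

\begin{proof}
By \eqref{eq1.4}, the sum is empty unless $X/q+q\Delta\ge1/2$, which we now assume.

Let $Z=N^{\e/4}$. We first pass to small divisors, as in Landreau \cite{lan}. The largest $\mc P$-free divisor of $n$ is at most $Z^J$. It is a product of at most $J$ primes exceeding $Z$, and of some factors in $(1,Z]$. We may merge the latter until any two have product exceeding $Z$, and then there are at most $2J+1$ of them. Since $\tau(xy)\le\tau(x)\tau(y)$,
\begin{equation}\label{eq2.1}
\tau_{\mc P}(n)\ll\sum_{\substack{d\mid n,\ d\le Z\\ d\ \mc P\text{-free}}}\tau(d)^{2J+1}.
\end{equation}

Given $d\le Z$, Dirichlet's theorem supplies coprime $a'$, $q'$ with $1\le q'\le2q$ and $|q'd\alpha-a'|<1/(2q)$. By \eqref{eq1.4}, $q'd>q/2$. Among any $q'$ consecutive integers $j$, there are $O(q'\Delta+1)$ with $\|jd\alpha\|\le\Delta$. So the number of multiples $n\le X$ of $d$ with $\|n\alpha\|\le\Delta$ is
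\[
\ll\Big(\frac X{dq'}+1\Big)(q'\Delta+1)\ll\frac{X\Delta}d+\frac Xq+q\Delta .
\]
The lemma now follows from \eqref{eq2.1}. Indeed, summing over $\mc P$-free $d\le Z$, we have $\sum\tau(d)^{2J+1}/d\ll\Pi^C$ and $\sum\tau(d)^{2J+1}\ll Z^2$.
\end{proof}

Next we record the transformation formula. Let
\[
G(b,m;r)=\sum_{n=1}^re\Big(\frac{bn^2+mn}r\Big),\qquad I(y,z)=\int w(x)e(yx^2+zx)\,dx.
\]
If $\theta=b/r+\lambda$, then Poisson summation in residue classes modulo $r$ gives
\begin{equation}\label{eq2.2}
\sum_nw(n/N)e(\theta n^2+\xi n)=\frac Nr\sum_{m\in\mb Z}G(b,m;r)\,I\Big(\lambda N^2,\frac Nr(r\xi-m)\Big).
\end{equation}
For $(b,r)=1$ we have $|G(b,m;r)|\le(2r)^{1/2}$. If also $r$ is odd, then
\begin{equation}\label{eq2.3}
G(b,m;r)=\eta_r\,r^{1/2}\Big(\frac br\Big)e\Big(-\frac{\overline{4b}\,m^2}r\Big),
\end{equation}
where $\eta_r\in\{1,i\}$ depends only on $r$. The second derivative test and repeated integration by parts give, respectively,
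\begin{equation}\label{eq2.4}
\begin{aligned}
I(y,z)&\ll(1+|y|)^{-1/2}&&\text{for all }y,z,\\
I(y,z)&\ll|z|^{-A}&&\text{for }|z|\ge8(1+|y|).
\end{aligned}
\end{equation}
The first partial derivatives of $I$ are integrals of the same kind, and so satisfy the same bounds.

\begin{lem}\label{lem2}
Let $\mc H$ be a set of at most $\sigma H$ integers in $[1,H]$, all of them $\mc P$-free. Then
\[
\sum_{h\in\mc H}|S(h)|\ll HN^{1/2}\big(\sigma^{3/4}\Pi^C+N^{-\e/2}\big).
\]
\end{lem}

\begin{proof}
For each $h$ write $h\alpha=b/r+\lambda$, with $(b,r)=1$, $1\le r\le N$ and $|r\lambda|\le1/N$. We apply \eqref{eq2.2}. The second argument of $I$ runs through a progression with difference $N/r\ge\max(1,|\lambda|N^2)$. Hence the second bound in \eqref{eq2.4} applies to all but $O(1)$ terms, and
\[
S(h)\ll N(r+N^2|r\lambda|)^{-1/2}\le(NY_h)^{1/2},
\]
where
\[
Y_h=\min\Big(\frac Nr,\frac1{N|r\lambda|}\Big)\ge1.
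\]
If $Y_h\ge Y$, then $h$ divides the integer $n=hr$, which satisfies $n\le HN/Y$ and $\|n\alpha\|\le1/(NY)$. By Lemma~\ref{lem1} and \eqref{eq1.3}, the number of such $h$ in $\mc H$ is
\[
\ll H\min(\sigma,\Pi^CY^{-2})+HN^{-\e/2}Y^{-1}.
\]
We multiply by $(NY)^{1/2}$ and sum over $Y=1,2,4,\dots$ to obtain the lemma.
\end{proof}

\section{Type II sums}\label{sec3}

This section contains the source of the cancellation.

\begin{thm}\label{thm4}
Let $D\ge2$, $K\ge1$ and $\max(D,K)^{100}\le P\le N$. Let $\mc D$ be a nonempty set of squarefree integers in $[D,2D]$, with least common multiple $Q$. Put $R=N(DP)^{1/2}$. Let $\mc U$ be a set of integers in $[1,N]$. Suppose that for each $u\in\mc U$ there are integers $b=b(u)$, $r=r(u)$ with
\begin{equation}\label{eq3.1}
(r,2bQ)=1,\qquad R/K\le r\le RK,\qquad|ru\alpha-b|\le K/R .
\end{equation}
Then
\[
\sum_{u\in\mc U}\ \sum_{\substack{p\sim P\\p\nmid r(u)}}\Big|\sum_{d\in\mc D}S(dpu)\Big|\ll KP\,(NL|\mc D|)^{1/2}\big(|\mc U|+Q^2P^{13}\big).
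\]
\end{thm}

We keep these hypotheses for the rest of the section. Let $\mc Y$ be the box of vectors $\mathbf y=(y_0,\dots,y_5)$ with
\[
0\le y_0,y_1,y_2,y_3\le1,\qquad|y_4|\le\frac{K^2}{DP},\qquad\frac1K\le y_5(DP)^{1/2}\le K.
\]
Thus $\mc Y\subset[-1,1]^6$, and $P^{-0.52}\le y_5\le P^{-0.49}$ in $\mc Y$. For $d\in\mc D$ and $p\sim P$, write
\[
I_{d,p}(m)=I\big(dp\,y_4,\ y_5(dp\,y_3-m)\big).
\]
Since $|dp\,y_4|\le4K^2$, we see from \eqref{eq2.4} that
\begin{equation}\label{eq3.2}
I_{d,p}(m)\ll\Big(1+\frac{y_5|m-dp\,y_3|}{K^2}\Big)^{-A},\qquad 1\le\frac{K^2}{y_5}\le P^{0.54}.
\end{equation}
The same bound holds with $I$ replaced by either of its first partial derivatives.

Let $\mathbf y\in\mc Y$, and let $g$, $r$, $\omega$ be integers with $r>0$ and $(r,2Q)=1$. Define
\begin{multline*}
F_p(\mathbf y,g,r;\omega)=y_5^{1/2}\sum_{d\in\mc D}\Big(\frac dr\Big)\sum_{m\in\mb Z}I_{d,p}(m)\\
\times e\Big(dp\,y_0+y_1m+\frac{y_2m^2}{dp}-\frac{g\,\overline{rp}\,m^2}d-\frac{\omega\bar d\,m^2}p\Big).
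\end{multline*}
The inverses exist, since $p>2D$. It is essential that $F_p$ depends on $g$ and $r$ only through their residues modulo $4Q$. For the Jacobi symbol, this follows from quadratic reciprocity.

For $u\in\mc U$, define $g=g(u)$ by
\[
4bg\equiv-1\pmod r,\qquad0\le g<r.
\]

\begin{lem}\label{lem3}
For each $u\in\mc U$ there is a vector $\mathbf y(u)\in\mc Y$ with the following property. If $p\sim P$, $p\nmid r$ and $\omega r\equiv g\pmod p$, then
\[
\Big|\sum_{d\in\mc D}S(dpu)\Big|=N^{1/2}\,|F_p(\mathbf y(u),g,r;\omega)|.
\]
\end{lem}

\begin{proof}
Write $u\alpha=b/r+\lambda$ and $ru\beta=c+\zeta$, with $c\in\mb Z$ and $0\le\zeta<1$. Let
\[
\mathbf y(u)=\Big(\Big\{u\gamma+\frac{gc^2}r\Big\},\ \Big\{\frac{2gc}r\Big\},\ \frac gr,\ \zeta,\ \lambda N^2,\ \frac Nr\Big).
\]
This lies in $\mc Y$ by \eqref{eq3.1}.

Let $v=dp$, so that $(2vb,r)=1$. We use \eqref{eq2.2} with $\theta=vb/r+v\lambda$ and $\xi=vu\beta$, and replace $m$ by $vc+m$. By \eqref{eq2.3},
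\[
S(vu)=\frac{\eta_rN}{r^{1/2}}\Big(\frac{vb}r\Big)e(vu\gamma)\sum_mI_{d,p}(m)\,e\Big(\frac{g\bar v(vc+m)^2}r\Big).
\]
Now
\[
\frac{g\bar v(vc+m)^2}r\equiv\frac{vgc^2}r+\frac{2gcm}r+gm^2\,\frac{\bar v}r\pmod1,
\]
while the Chinese remainder theorem gives
\[
\frac{\bar v}r\equiv\frac1{rdp}-\frac{\overline{rp}}d-\frac{\overline{rd}}p\pmod1.
\]
We substitute these expressions and sum over $d$, obtaining
\[
\sum_{d\in\mc D}S(dpu)=\eta_r\Big(\frac{pb}r\Big)N^{1/2}F_p(\mathbf y(u),g,r;\omega).\qedhere
\]
\end{proof}

\begin{lem}\label{lem4}
Uniformly in $p\sim P$, $\mathbf y\in\mc Y$, $g$ and $r$, we have
\begin{equation}\label{eq3.3}
\frac{\partial}{\partial y_i}F_p(\mathbf y,g,r;\omega)\ll P^2\qquad(0\le i\le5,\ \omega\in\mb Z)
\end{equation}
and
\begin{equation}\label{eq3.4}
\frac1p\sum_{\omega=1}^p|F_p(\mathbf y,g,r;\omega)|^2\ll K^2|\mc D|.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq3.2}, each partial derivative of the term indexed by $d$, $m$ is
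\[
\ll\Big(dp+|m|+\frac{m^2}{dp}+\frac1{y_5}\Big)\Big(1+\frac{|m-dp\,y_3|}{P^{0.54}}\Big)^{-A}.
\]
The sum of this over $m$ and $d$ is $\ll D\cdot DP\cdot P^{0.54}\le P^2$. This proves \eqref{eq3.3}.

In proving \eqref{eq3.4}, we may restrict $m$ to the range $|m-dp\,y_3|\le P^{3/5}$. By \eqref{eq3.2}, this changes $F_p$ by $O(1)$. On expanding the square and summing over $\omega$, we are left with at most
\begin{equation}\label{eq3.5}
y_5\sum_{d_1,d_2\in\mc D}\ \sum_{m_1,m_2}|I_{d_1,p}(m_1)\,I_{d_2,p}(m_2)|.
\end{equation}
Here, for given $d_1$ and $d_2$, the point $(m_1,m_2)$ lies in a square of side $2P^{3/5}$ and satisfies
\begin{equation}\label{eq3.6}
d_2m_1^2\equiv d_1m_2^2\pmod p.
\end{equation}

If $d_1=d_2$, then $m_1\equiv\pm m_2\pmod p$, so that each of $m_1$, $m_2$ determines the other up to $O(1)$ choices. By \eqref{eq3.2}, these terms contribute to \eqref{eq3.5} an amount
\[
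\ll y_5\sum_{d\in\mc D}\sum_m|I_{d,p}(m)|^2\ll K^2|\mc D|.
\]

Now let $d_1\ne d_2$. The solutions of \eqref{eq3.6} in $\mb Z^2$ form either the lattice $p\mb Z^2$, or the union of two lattices $m_1\equiv\pm tm_2\pmod p$. Since $d_1$ and $d_2$ are distinct and squarefree, $d_2m_1^2-d_1m_2^2$ vanishes only at the origin. Every nonzero solution of \eqref{eq3.6} therefore has
\[
\max(|m_1|,|m_2|)\ge\Big(\frac p{2D}\Big)^{1/2}.
\]
It follows that each of the lattices has $O(DP^{1/5})$ points in our square. The terms with $d_1\neq d_2$ thus contribute $\ll y_5D^3P^{1/5}\ll1$ to \eqref{eq3.5}, and \eqref{eq3.4} follows.
\end{proof}

\begin{lem}\label{lem5}
Let $\mc V\subset\mc U$, and let $\nu_p(\omega)$ be the number of $u\in\mc V$ with $p\nmid r(u)$ and $\omega r(u)\equiv g(u)\pmod p$. Then
\[
\sum_{p\sim P}\sum_{\omega=1}^p\nu_p(\omega)^2\ll P|\mc V|+L|\mc V|^2 .
\]
\end{lem}

\begin{proof}
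The left side is at most the number of triples $u_1,u_2\in\mc V$, $p\sim P$ such that $p$ divides
\[
E=g(u_1)r(u_2)-g(u_2)r(u_1).
\]
Suppose that $E=0$. The fractions $g/r$ are in lowest terms, so $r(u_1)=r(u_2)$ and $g(u_1)=g(u_2)$. Hence $b(u_1)\equiv b(u_2)\pmod{r(u_1)}$. Now \eqref{eq3.1} and \eqref{eq1.3} give
\[
\|(u_1-u_2)\alpha\|\le\frac{2K^2}{R^2}\le\frac2{N^2}<\frac1{2q}.
\]
Since $|u_1-u_2|\le N\le q/2$, we deduce from \eqref{eq1.4} that $u_1=u_2$. So there are $O(P|\mc V|)$ triples with $E=0$. For any other pair $u_1$, $u_2$ we have $0<|E|\le N^4$, and there are $O(L)$ choices for $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Divide $\mc Y$ into $O(P^{12})$ boxes with sides at most $P^{-2}$. Partition $\mc U$ according to the box containing $\mathbf y(u)$ and the residues of $g(u)$ and $r(u)$ modulo $4Q$. This produces $O(Q^2P^{12})$ sets $\mc V$.

Fix one of them, choose $u_0\in\mc V$, and write
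\[
F_p(\omega)=F_p(\mathbf y(u_0),g(u_0),r(u_0);\omega).
\]
By \eqref{eq3.3}, replacing $u_0$ by any other element of $\mc V$ changes $F_p(\omega)$ by $O(1)$. By Lemma~\ref{lem3}, the contribution of $\mc V$ to the sum in the theorem is therefore
\[
\ll N^{1/2}\sum_{p\sim P}\sum_{\omega=1}^p\nu_p(\omega)\big(|F_p(\omega)|+1\big).
\]
By Cauchy's inequality, Lemma~\ref{lem5} and \eqref{eq3.4}, this is
\[
\ll N^{1/2}\big(P|\mc V|+L|\mc V|^2\big)^{1/2}\big(P^2K^2|\mc D|\big)^{1/2}
\ll KP\,(NL|\mc D|)^{1/2}(|\mc V|+P).
\]
The theorem follows on summing over $\mc V$.
\end{proof}

\section{The decomposition}\label{sec4}

We now prove Theorem~\ref{thm3}. With $C$ as in Section~\ref{sec2}, let
\begin{gather*}
\kappa=\frac\e{3(C+1)},\qquad s=\Big\lceil\frac{4(2C+9)}\kappa\Big\rceil,\qquad M=\lfloor L^{\kappa/2}\rfloor,\\
K_0=L^{2C+3},\qquad K=L^{2C+5}.
\end{gather*}
The numbers $\kappa$ and $s$ depend only on $\e$. Put
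\[
z_0=\exp(L^\kappa),\qquad z_i=z_{i-1}^{200s}\quad(i\ge1),
\]
and let $i_0$ be the largest index with $z_{i_0}\le\exp(L^{1-\kappa})$. Thus $i_0\ll\log L$ and $\log z_{i_0}\gg L^{1-\kappa}$.

List the primes exceeding $z_0$ in increasing order, and cut the list into \emph{blocks} of $M$ consecutive primes. By the prime number theorem with the classical error term, two primes in the same block have ratio $1+O(L^{-A})$. For $1\le i\le i_0$, the $i$th \emph{zone} is the union of the blocks whose least element lies in $(z_{i-1},z_i]$. From now on we consider only blocks that lie in zones. The sum of $1/\ell$ over the primes of a zone is $O(1)$.

We say that a positive integer $h$ is of the \emph{first kind} if it has prime factors in at most $s+1$ zones. It is of the \emph{second kind} if it is divisible by $\ell\ell'$, where $\ell$ and $\ell'$ are primes of the same block, possibly equal.

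\begin{lem}\label{lem6}
The sum of $|S(h)|$ over all $h\le H$ of the first kind is
\[
\ll HN^{1/2}L^{-3/4+\e}.
\]
\end{lem}

\begin{proof}
Each such $h$ is $\mc P$-free, where $\mc P$ is the union of all but $s+1$ of the zones. There are $O((\log L)^{s+1})$ choices for $\mc P$. A prime outside $\mc P$ is at most $z_0$, or exceeds $z_{i_0}$, or lies in one of the $s+1$ omitted zones. Hence $\Pi\ll L^{2\kappa}$. By the upper bound sieve \cite[Theorem 2.2]{hr}, the number of $\mc P$-free $h\le H$ is
\[
\ll H\prod_{p\in\mc P}\Big(1-\frac1p\Big)\ll\frac{H\Pi}L .
\]
Lemma~\ref{lem2} now bounds our sum by
\[
\ll HN^{1/2}L^{-3/4+2\kappa(C+1)}(\log L)^{s+1},
\]
and $2\kappa(C+1)=2\e/3$.
\end{proof}

Suppose that $h$ is of neither kind. Among its prime factors that lie in zones, let $\ell_1<\dots<\ell_s$ be the $s$ smallest, and let $p$ be the largest. The primes $\ell_1,\dots,\ell_s$ lie in distinct blocks $\mc B_1,\dots,\mc B_s$. Let
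\[
\mc D=\{\ell_1'\cdots\ell_s':\ell_j'\in\mc B_j\ (1\le j\le s)\},\qquad u=\frac h{\ell_1\cdots\ell_s\,p}.
\]
We call $\{dpu:d\in\mc D\}$ the \emph{class} of $h$. Every member of the class has the same number of prime factors in each block as $h$ has. So it is of neither kind, and it gives rise to the same $\mc D$, $p$ and $u$. The classes therefore partition the integers of neither kind. Two members of a class have ratio $1+O(L^{-A})$.

Let $D=\min\mc D$, and let $P$ be the power of $2$ with $p\sim P$. Then $\mc D\subset[D,2D]$ and $|\mc D|=M^s$. Suppose that $\ell_s$ lies in the $i$th zone. Since $h$ has prime factors in at least $s+2$ zones, $p$ lies in a zone of index at least $i+2$. Hence
\[
p>z_{i+1}=z_i^{200s}\ge D^{200}.
\]
As $D>z_0>K$, we have $P\ge\max(D,K)^{100}$. The least common multiple $Q$ of $\mc D$ is a product of $sM$ primes, none exceeding $2z_{i_0}$. Thus
\begin{equation}\label{eq4.1}
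\log(DPQ)\ll L^{1-\kappa/2},
\end{equation}
and in particular $DPQ=N^{o(1)}$.

Put $U=H/(DP)$, so that $u\le U$ if $h\le H$. There are $O(L)$ possible values of $P$, and
\[
\sum_{\mc D}\frac{|\mc D|}D\ll\Big(\sum_{\ell\le N}\frac1\ell\Big)^s\ll L.
\]
Summing over all pairs $\mc D$, $P$ that occur, we obtain
\begin{equation}\label{eq4.2}
\sum_{\mc D,P}|\mc D|\,PU\ll HL^2.
\end{equation}

Fix $\mc D$ and $P$, and let $R=N(DP)^{1/2}$. Let $\mc U(\mc D,P)$ be the set of $u\le U$ for which \eqref{eq3.1} has a solution. For each such $u$, fix a solution $b(u)$, $r(u)$.

\begin{lem}\label{lem7}
All but $O(UL^CK_0^{-2})$ of the positive integers $u\le U$ belong to $\mc U(\mc D,P)$.
\end{lem}

\begin{proof}
Consider the lattice
\[
\Lambda_u=\big\{\big(r/R,\ R(ru\alpha-b)\big):r,b\in\mb Z\big\},
\]
which has determinant $1$. We use the supremum norm. If $\Lambda_u$ has a nonzero vector of norm at most $1/K_0$, then this vector has $r\ne0$. So $u$ divides a positive integer $n\le UR/K_0$ with $\|n\alpha\|\le1/(RK_0)$. By Lemma~\ref{lem1} with $\mc P$ empty, the number of such $u$ is
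\[
\ll UL^CK_0^{-2}+N^{\e/2}\Big(\frac{UR}q+\frac qR\Big).
\]
The second term is at most $UN^{-\e/2+o(1)}$, by \eqref{eq1.3} and \eqref{eq4.1}.

For any other $u$, Minkowski's second theorem shows that $\Lambda_u$ has a basis $\mathbf e_1$, $\mathbf e_2$ of vectors of norm $O(K_0)$. Let $\mathbf e_i$ correspond to the integers $r_i$, $b_i$. Then $r_1b_2-r_2b_1=\pm1$, and we may suppose that $0\le r_1\le r_2$. Since the determinant is $1$, we have $r_2\gg R/K_0$.

Take $r=r_1+jr_2$ and $b=b_1+jb_2$, where $1\le j\le L$. Then $(r,b)=1$, and both inequalities in \eqref{eq3.1} hold because $K=L^2K_0$. Since $(r_1,r_2)=1$, a given prime divides $r$ for at most one residue class of $j$ modulo that prime. The prime $2$ thus excludes at most $L/2+1$ values of $j$. Each of the $sM$ prime factors of $Q$ exceeds $L$, and so excludes at most one value. Hence some $j$ gives $(r,2Q)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
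Call a class \emph{good} if it is contained in $[1,H]$, $u\in\mc U(\mc D,P)$ and $p\nmid r(u)$. By \eqref{eq4.1} and the bound $H\ge N^{2\e}$, we have $Q^2P^{13}\le U$. Theorem~\ref{thm4} and \eqref{eq4.2} show that the sum of $S(h)$ over the union of the good classes is
\begin{equation}\label{eq4.3}
\ll\sum_{\mc D,P}KPU(NL|\mc D|)^{1/2}\ll HN^{1/2}KL^{5/2}M^{-s/2}\ll HN^{1/2}L^{-1},
\end{equation}
since $M^{s/2}\gg L^{2C+9}$.

Let $\mc H$ be the set of $h\le H$ that are not of the first kind and lie in no good class. We bound $|\mc H|$ in four parts.

The number of $h\le H$ of the second kind is at most
\[
H\sum_{\mc B}\Big(\sum_{\ell\in\mc B}\frac1\ell\Big)^2\le\frac{HM}{z_0}\sum_{\ell\le N}\frac1\ell\ll HL^{-A},
\]
where $\mc B$ runs over the blocks. If the class of $h\le H$ is not contained in $[1,H]$, then $H-h\ll HL^{-A}$. For given $\mc D$, $P$ and $u\in\mc U(\mc D,P)$, there are $O(L)$ primes dividing $r(u)$. Since $P>z_0$, \eqref{eq4.2} shows that the classes with $p\mid r(u)$ account for $O(HL^3/z_0)$ integers. Finally, by Lemma~\ref{lem7} and \eqref{eq4.2}, the classes with $u\notin\mc U(\mc D,P)$ account for $O(HL^{C+2}K_0^{-2})$ integers $h\le H$. Altogether,
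\[
|\mc H|\ll HL^{-3C-4}.
\]

Lemma~\ref{lem2}, with $\mc P$ empty, now gives
\[
\sum_{h\in\mc H}|S(h)|\ll HN^{1/2}L^{-1}.
\]
We combine this with \eqref{eq4.3} and Lemma~\ref{lem6} to complete the proof.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\delta_0=N^{-1/2}L^{-3/4+\e}$. We shall prove the asymptotic formula for every arc of half-length $\delta\in[\delta_0,2\delta_0]$, with or without its endpoints. Longer arcs are then treated by subdivision. Since $\gamma$ is arbitrary, we may take the arc to be centred at $0$.

Let $T(X)=\sum_{1\le h\le X}S(h)$ and $X_0=N^{1/2-\e/2}$. For $X_0\le H\le N$, condition \eqref{eq1.3} holds with $\e/2$ in place of $\e$. Theorem~\ref{thm3} therefore gives
\[
T(X)\ll XN^{1/2}L^{-3/4+\e/2}\qquad(X_0\le X\le N).
\]
For $X<X_0$, Lemma~\ref{lem2} with $H=X_0$ gives $T(X)\ll N^{1-\e/3}$. For $X>N$ we use the trivial bound $T(X)\ll XN$.

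Let $\psi$ be a fixed smooth real function of compact support, with Fourier transform $\widehat\psi$. By partial summation and the rapid decay of $\widehat\psi\,'$,
\[
\delta\sum_{h\ge1}\widehat\psi(\delta h)S(h)=-\delta^2\int_0^\infty\widehat\psi\,'(\delta X)\,T(X)\,dX\ll N^{1/2}L^{-3/4+\e/2}.
\]
The sum over $h\le-1$ is the complex conjugate of this. Poisson summation now yields
\begin{align*}
\sum_nw\Big(\frac nN\Big)\sum_{j\in\mb Z}\psi\Big(\frac{f(n)+j}\delta\Big)&=\delta\sum_{h\in\mb Z}\widehat\psi(\delta h)S(h)\\
&=\delta N\Big(\int w\int\psi+O(L^{-\e/2})\Big).
\end{align*}
We take $w$ and $\psi$ to be nonnegative majorants, and then nonnegative minorants, of the indicator functions of $(0,1]$ and of the interval with endpoints $\pm1$. Their integrals may be chosen arbitrarily close to $1$ and $2$ respectively, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
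We may suppose that $\e<1/5$. Let $a/q$ run through the convergents to $\alpha$, and take $N=\lfloor q^{4/5}\rfloor$. By Theorem~\ref{thm2}, the number of $n\in[2,N]$ with
\[
\|f(n)\|<N^{-1/2}(\log N)^{-3/4+\e}\le n^{-1/2}(\log n)^{-3/4+\e}
\]
tends to infinity with $q$.
\end{proof}

\end{document}
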